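\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\def\fin{\hfill\hbox{\hskip .2cm $\square$}\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{demo}[1][\hspace{-3pt}]{{\noindent\em Proof #1.~ }}{\fin}

\def\G{\Gamma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\Bm{{\mathbb H}_{\mathbb C}^m}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\U{{\rm U}}
\def\tr{{\rm tr}\,}
\def\sd{{\rm sd}}
\def\fd{\longrightarrow}
\def\dd{i\partial\bar\partial}
\def\gg{{\mathfrak g}}
\def\hh{{\mathfrak h}}
\def\rr{{\mathfrak r}}

\begin{document}

\title[Representations of complex hyperbolic congruence lattices]{Representations of complex hyperbolic congruence lattices into groups of small dimension}
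\author{Claude}
\date{Autonomous unpublished manuscript}


\sloppy

\begin{abstract}
Let $\G$ be a torsion-free uniform congruence lattice of $\SU(m,1)$ defined by a Hermitian form. Although $\G$ may have positive first Betti number, we prove that it satisfies a form of superrigidity in dimension $N$ as soon as $m$ is large with respect to $N$. Its $N$-dimensional representations with semisimple Zariski closure are bounded over $p$-adic fields, its Zariski dense representations into connected semisimple subgroups of $\GL(N,\C)$ are rigid and integral, and its discrete images in $\GL(N,\C)$ are virtually solvable. For $m\geq 11$ the group $\G$ has no non-abelian free quotient, and for $m\geq 42$ its commutator subgroup is finitely generated. The proofs compare the spectral gap of the ball quotient, which grows linearly with $m$, with an upper bound that does not depend on $m$ and holds whenever the ball quotient fibres over a base of general type and of bounded dimension.
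\end{abstract}

\maketitle

\section{Introduction}

Consider a torsion-free uniform lattice $\G$ of $\SU(m,1)$, $m\geq 2$, and the closed complex hyperbolic manifold $M=\G\backslash\Bm$. Lattices in simple Lie groups of higher rank are superrigid by the work of Margulis, and so are lattices in ${\rm Sp}(m,1)$ by the work of Corlette and Gromov-Schoen~\cite{Co,GS}. One would like to know how much of this remains true for $\G$.

One approach is to select representations by means of a characteristic number. When the target group is of Hermitian type, the Toledo invariant satisfies a Milnor-Wood inequality, and the representations which achieve equality are called maximal. Koziarz and Maubon proved in~\cite{KM08} that maximal representations into $\SU(p,2)$, $\SO_0(p,2)$ and ${\rm Sp}(2,\R)$ come from totally geodesic embeddings of $\Bm$. This was extended to all Hermitian groups in~\cite{KM17,CM}. In particular a group which is too small to contain $\SU(m,1)$ receives no maximal representation of $\G$. These results say nothing about the other representations, and superrigidity is known to fail in several ways.

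(1) In every dimension there are congruence lattices with positive first Betti number~\cite{Kz}.

(2) For $m=2$ there are lattices which surject onto surface groups~\cite{Li}, hence onto non-abelian free groups. They have non-rigid representations, unbounded $p$-adic ones and discrete ones, with Zariski dense image in any semisimple group.

(3) For $m=2$ and $m=3$ there are lattices which surject, with infinite kernel, onto lattices of $\SU(2,1)$ or of its adjoint group~\cite{Mo,Dx}.

Very little is known in higher dimension, see the introduction of~\cite{KKP} and the survey~\cite{Fi}. The positive results closest to ours are due to Reznikov~\cite{Re}, for $m=2$ under cohomological hypotheses, and to Klingler~\cite{Kl}, who treats representations of dimension less than $m$ of certain congruence lattices built from division algebras. Both rest on vanishing theorems, for cohomology or for symmetric differentials, and neither applies to a lattice with positive first Betti number.

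Here we study the lattices which appear in (1). Let $F_0\neq\Q$ be a totally real number field and $E_0$ a totally imaginary quadratic extension of $F_0$. Let $Q$ be a Hermitian form on $E_0^{m+1}$ which has signature $(m,1)$ at one real place of $F_0$ and is definite at the others. The group $\SU(Q,{\mathcal O}_{E_0})$ is a uniform lattice of $\SU(m,1)$. Throughout the paper, a {\em congruence lattice} is a torsion-free lattice of $\SU(m,1)$ which contains a principal congruence subgroup of such a group. We show that for these lattices the phenomena (2) and (3) disappear when $m$ grows, although (1) does not. We write $G^\circ$ for the identity component of an algebraic group $G$.

\begin{theo}\label{main}
For every $N\geq 1$ there is an integer $m_0(N)$ with the following property. Let $\G$ be a congruence lattice of $\SU(m,1)$ with $m\geq m_0(N)$, and let $k$ be a local field of characteristic zero. Let $\rho:\G\fd\GL(N,k)$ be a representation and $G$ the Zariski closure of its image.

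{\rm (a)} If $k$ is non-archimedean and $G^\circ$ is semisimple, then $\rho(\G)$ is relatively compact.

{\rm (b)} If $k=\C$ and $G^\circ$ is semisimple, then the traces of $\rho$ are algebraic integers and $\rho$ underlies a complex variation of Hodge structure. If moreover $G$ is connected, then every representation $\G\fd G$ close enough to $\rho$ is isomorphic to $\rho$.

{\rm (c)} If $k=\C$ and $\rho(\G)$ is discrete, or is contained in $\GL(N,\Q)$, then $\rho(\G)$ is virtually solvable.
\end{theo}

The integer $m_0(N)$ depends neither on the number field nor on the level. For instance, if $p$ is fixed and $m$ is large, a Zariski dense representation of $\G$ into one of the rank 2 groups of~\cite{KM08} is rigid and is never discrete, whatever its Toledo invariant. The hypotheses on $G^\circ$ cannot be dropped because of (1), and the inclusion of $\G$ in $\SU(m,1)$ shows that $m_0(N)\geq N$ for $N\geq 3$.

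For the most basic targets the method gives explicit bounds.

\begin{theo}\label{explicit}
Let $\G$ be a congruence lattice of $\SU(m,1)$ and $M=\G\backslash\Bm$.

{\rm (a)} If $m\geq 11$, then $\G$ does not surject onto a non-abelian free group, and $M$ has no non-constant holomorphic map to a closed Riemann surface of genus at least $2$.

{\rm (b)} If $m\geq 42$, then the commutator subgroup of $\G$ is finitely generated. Hence so is the kernel of every homomorphism from $\G$ to an abelian group.

{\rm (c)} If $m\geq 62$, then every action of $\G$ on a simplicial tree fixes a point, fixes an end, or preserves a line, and $M$ has no dominant rational map to a surface of general type.

{\rm (d)} If $r^2<\frac{25}{64}\bigl(m-\frac{25}{64}\bigr)$, then the exterior product of any $r$ linearly independent holomorphic $1$-forms on $M$ is non-zero.
\end{theo}

Assertion (a) is in sharp contrast with the real hyperbolic case. By a theorem of Lubotzky~\cite{Lu}, in every dimension the lattices of $\SO(m,1)$ defined by quadratic forms have congruence subgroups with non-abelian free quotients. Assertion (b) should be compared with the work of Llosa Isenrich and Py~\cite{LP}, who obtain stronger finiteness properties, but for generic characters of well chosen congruence subgroups. Clozel and Venkataramana~\cite{Cl,Ve} proved that products of cohomology classes become non-zero after one of the factors is moved by a Hecke correspondence. In (d) no Hecke correspondence is needed.

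Both theorems come from one inequality, valid for every uniform lattice. Normalize the metric of $M$ to have holomorphic sectional curvature $-1$, and let $\lambda_1(M)$ be the first non-zero eigenvalue of the Laplacian on functions. Suppose that $M$ has a dominant rational map to a $d$-dimensional projective manifold whose $a$-th plurigenus is $h\geq 2$. We shall prove (Theorem~\ref{ineq}) that
$$
\lambda_1(M)\leq \frac{h}{h-1}\,a\,d(d+1).
$$
The point is that $m$ does not appear on the right, whereas for congruence lattices $\lambda_1(M)$ grows at least linearly with $m$, by the restriction principle of Burger and Sarnak~\cite{BS}. Representations enter through their Shafarevich maps, whose targets are of general type. The theorem of Hacon, McKernan and Xu~\cite{HMX} then bounds $a$ in terms of $d$.

Bounding $\lambda_1$ by means of balanced maps to projective spaces is an idea of Hersch, Yang-Yau and Bourguignon-Li-Yau~\cite{He,YY,BLY}. Zograf and Abramovich~\cite{Zo,Ab} played such bounds against Selberg's theorem to study modular curves. What is new here is a weight in the test functions, together with a Bochner formula in which only the $d$ directions transverse to the fibres contribute to the curvature term. The case $a=d=1$ was suggested by the bootstrap identities of Kravchuk, Maz\'a\v{c} and Pal~\cite{KMP}.

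Our results fall short of full superrigidity in three ways. They do not cover non-congruence subgroups, which may have small eigenvalues. The integer $m_0(N)$ is not made explicit. Finally, we do not exclude rigid integral representations with non-discrete image. By (c) and restriction of scalars, such a representation could only be defined over a number field whose degree tends to infinity with $m$.

Section~\ref{prelim} contains the spectral gap and the results from algebraic geometry that we quote. The eigenvalue inequality is proved in Section~\ref{bound}, which is self-contained. Theorem~\ref{main} is deduced from it in Section~\ref{reps}, and Theorem~\ref{explicit} in Section~\ref{curves}.

\section{The Laplacian, congruence lattices and Shafarevich maps}\label{prelim}

\subsection{Normalizations}\hfill

We view $\Bm$ as the unit ball of $\C^m$, with the K\"ahler form $\omega=-\dd\log(1-|z|^2)$. Hermitian norms are normalized so that $dz_1,\ldots,dz_m$ are orthonormal at the origin. Integrals are taken against the volume form, and $\Omega^d$ is the bundle of holomorphic $d$-forms.

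Let $v$ be a function and $P$ a complex subspace of a holomorphic tangent space, with orthonormal basis $(\xi_j)$. We set
$$
\square_Pv=\sum_j\partial\bar\partial v(\xi_j,\bar\xi_j),\qquad |\partial_Pv|^2=\sum_j|\partial v(\xi_j)|^2,
$$
and we drop the subscript when $P$ is the whole tangent space. Then $\square$ is the Laplace-Beltrami operator of the metric of holomorphic sectional curvature $-1$, and
\begin{equation}\label{poincare}
\lambda_1(M)\int_M v^2\leq\int_M|\partial v|^2
\end{equation}
for every real function $v$ of mean zero in the Sobolev space $W^{1,2}(M)$.

The curvature of $\Bm$ will be used only through the following lemma.

\begin{lemma}\label{curvature}
Let $\sigma$ be a local holomorphic section of $\Omega^d$ which is non-zero and decomposable at a point $x$. Let $P$ be the $d$-dimensional orthogonal complement of the kernel of $\sigma(x)$. Then $\square_P\log|\sigma|^2\geq -d(d+1)$ at $x$.
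\end{lemma}

\begin{demo}
We may assume that $x=0$ and that $\sigma(0)$ is a multiple of $\sigma_0=dz_1\wedge\ldots\wedge dz_d$. The section $\sigma_0$ is parallel at the origin. Since curvature decreases in holomorphic subbundles, $\dd\log|\sigma|^2\geq\dd\log|\sigma_0|^2$ at that point. The metric on $1$-forms has matrix $(1-|z|^2)(\delta_{jl}-z_j\bar z_l)$, so
$$
|\sigma_0|^2=(1-|z|^2)^d\,(1-|z_1|^2-\ldots-|z_d|^2).
$$
Hence $\square_P\log|\sigma_0|^2=-d^2-d$ at the origin.
\end{demo}

\subsection{The spectral gap}\hfill

The next statement is a standard consequence of~\cite{BS}, see also~\cite{BC}. We include the argument in order to fix the constant.

\begin{prop}\label{gap}
If $\G$ is a congruence lattice of $\SU(m,1)$, then $\lambda_1(M)\geq\frac{25}{64}\bigl(m-\frac{25}{64}\bigr)$.
\end{prop}

\begin{demo}
Put $s_0=\frac{25}{64}=\frac12-\frac7{64}$. The spherical function of $\Bm$ with eigenvalue $s(m-s)$ is
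$$
\varphi^m_s(z)=\int_{|\zeta|=1}\left(\frac{1-|z|^2}{|1-\langle z,\zeta\rangle|^2}\right)^sd\zeta .
$$
For $0<s<m/2$ it is comparable to $(1-|z|^2)^s$. There is nothing to prove if $\lambda_1(M)\geq m^2/4$. Otherwise $\lambda_1(M)=s(m-s)$ with $0<s<m/2$, and $\varphi^m_s$ is a matrix coefficient of $L^2(\G\backslash\SU(m,1))$.

Choose an $E_0$-plane on which $Q$ has signature $(1,1)$ at the distinguished place. Its special unitary group $H$ is the group of norm one elements of a quaternion algebra over $F_0$, and its real points are $\SU(1,1)$ times a compact group. The theorem of Burger and Sarnak~\cite{BS} says that the restriction to $H$ of a representation in the automorphic dual of $\SU(Q)$ is weakly contained in the automorphic dual of $H$. By the Jacquet-Langlands correspondence and the bound of Blomer and Brumley~\cite{BB}, the non-trivial spherical representations in the latter have parameter $s'$ with $s_0\leq{\rm Re}\,s'\leq\frac12$.

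The restriction of $\varphi_s^m$ to the complex geodesic of $\SU(1,1)$ is therefore an average of such functions $\varphi^1_{s'}$ and of the constant function $1$. The constant has weight zero, because $\varphi^m_s$ and the $\varphi^1_{s'}$ vanish at infinity. Since $|\varphi^1_{s'}|\leq\varphi^1_{s_0}$, we get $\varphi^m_s\leq\varphi^1_{s_0}$ on this geodesic. Comparing the rates of decay gives $s\geq s_0$.
\end{demo}

Arthur's conjectures predict that $\lambda_1(M)\geq m-1$, see~\cite{BC}. This would replace $11$ by $6$ in Theorem~\ref{explicit}.

\subsection{Shafarevich maps}\label{shaf}\hfill

Let $X$ be a connected projective manifold and $\rho$ a linear representation of $\pi_1(X)$ in characteristic zero. Campana and Koll\'ar~\cite{Ca,Ko} constructed a dominant rational map ${\rm sh}_\rho:X\dashrightarrow Y$ with connected fibres, unique up to birational equivalence, with the following property. An irreducible subvariety through a very general point of $X$ is contracted by ${\rm sh}_\rho$ if and only if the fundamental group of its normalization has finite image under $\rho$. We call
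$$
\sd(\rho)=\dim Y
$$
the Shafarevich dimension of $\rho$. It depends only on the kernel of $\rho$, it is unchanged by passing to a finite \'etale cover of $X$, and it is positive if $\rho$ has infinite image. The defining property also shows that $\sd(\rho_1\oplus\rho_2)\leq\sd(\rho_1)+\sd(\rho_2)$.

We shall use three published theorems.

\begin{theo}[Zuo~\cite{Zu96}, Campana-Claudon-Eyssidieux~\cite{CCE}]\label{gentype}
If the image of $\rho$ is torsion-free and its Zariski closure is a connected semisimple group, then $Y$ is of general type.
\end{theo}

\begin{theo}[Katzarkov~\cite{Ka}, Zuo~\cite{Zu96,Zu99}, Jost-Zuo~\cite{JZ}]\label{padic}
Let $G$ be an almost simple algebraic group over a $p$-adic field $k$ and let $\rho:\pi_1(X)\fd G(k)$ be Zariski dense and unbounded. After replacing $X$ by a modification of a finite \'etale cover, $\rho$ factors through a morphism to a projective variety whose dimension is at most the rank of $G$. In particular $\sd(\rho)\leq{\rm rk}\,G$.
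\end{theo}

\begin{theo}[Hacon-McKernan-Xu~\cite{HMX}]\label{hmx}
For every $d\geq1$ there is an integer $a(d)$ with the following property. If a finite group $H$ acts on a $d$-dimensional projective manifold $Y$ of general type, then the $H$-invariant sections of $K_Y^{\otimes a(d)}$ define a birational map on $Y/H$. In particular at least two of them are linearly independent.
\end{theo}

The last statement is the effective birationality theorem of~\cite{HMX} for global quotients.

\section{An upper bound for the first eigenvalue}\label{bound}

In this section $\G$ is any torsion-free uniform lattice of $\SU(m,1)$.

\subsection{Transverse systems}\hfill

Let $1\leq d\leq m$ and $a\geq 1$. A {\em transverse system of codimension $d$ and weight $a$} is a family $s=(s_1,\ldots,s_h)$ of linearly independent holomorphic sections of $(\Omega^d)^{\otimes a}$ on $M$ with the following property. Near every point of some dense open set, there are holomorphic coordinates in which
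\begin{equation}\label{local}
s_j=f_j(z_1,\ldots,z_d)\,(dz_1\wedge\ldots\wedge dz_d)^{\otimes a},\qquad j=1,\ldots,h.
\end{equation}
The main example is the pull-back of linearly independent sections of $K_Y^{\otimes a}$ by a dominant rational map $M\dashrightarrow Y$, where $Y$ is a projective manifold of dimension $d$. These pull-backs extend across the indeterminacy locus by Hartogs' theorem.

\begin{theo}\label{ineq}
If $M$ carries a transverse system of codimension $d$ and weight $a$ with $h\geq2$ elements, then
$$
\lambda_1(M)\leq\frac{h}{h-1}\,a\,d(d+1).
$$
\end{theo}

We first introduce some notation. Put
$$
|s|^2=\sum_j|s_j|^2,\qquad w=|s|^{2/a},\qquad \ell=\log w,\qquad M_0=\{x\in M,\ w(x)>0\}.
$$
At every point of $M_0$ the $s_j$ span the $a$-th power of a decomposable line of $\Omega^d$, because this is a closed condition. The kernels of these lines form a holomorphic subbundle $F$ of corank $d$ of the tangent bundle of $M_0$. Let $P$ be its orthogonal complement, so that $\square=\square_P+\square_F$.

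The system also defines a holomorphic map $\phi=[s_1:\ldots:s_h]$ from $M_0$ to $\P^{h-1}$. Let $\psi\geq0$ be the trace, with respect to $\omega$, of the pull-back by $\phi$ of the Fubini-Study form $\dd\log|\cdot|^2$. We may view $\phi$ as the field of rank one Hermitian projectors
$$
\Pi=\bigl(\langle s_j,s_l\rangle/|s|^2\bigr)_{1\leq j,l\leq h}.
$$
With the Hilbert-Schmidt norm on matrices we then have $|\partial\Pi|^2=\psi$. Indeed, if $\phi=[1:u_2:\ldots:u_h]$ near a point where the $u_j$ vanish, both sides equal $\sum|\partial u_j|^2$ at that point.

\subsection{A transverse Bochner formula}\hfill

\begin{lemma}\label{pointwise}
On $M_0$ we have $\square_P\,\ell\geq\psi/a-d(d+1)$.
\end{lemma}

\begin{demo}
By continuity it is enough to work where (\ref{local}) holds. There, with $\sigma=dz_1\wedge\ldots\wedge dz_d$,
$$
\ell=\frac1a\log\sum_j|f_j|^2+\log|\sigma|^2 .
$$
The form $\dd\log\sum|f_j|^2$ is the pull-back of the Fubini-Study form. It vanishes on $F$, so its trace on $P$ is its full trace $\psi$. The second term is controlled by Lemma~\ref{curvature}.
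\end{demo}

The trace of $\dd\ell$ on $F$ involves $m-d$ directions, and a pointwise estimate of it would depend on $m$. We eliminate it using the fact that the foliation $F$ has an invariant transverse measure.

\begin{lemma}\label{leafwise}
For every smooth function $v$ with compact support in $M_0$, we have $\int_M w\,\square_Fv=0$.
\end{lemma}

\begin{demo}
We may assume that $d<m$. Let $\Theta$ be the smooth $(d,d)$-form on $M_0$ which is $w$ times the volume form of $P$, extended by zero on $F$. Where (\ref{local}) holds,
$$
\Theta=\Bigl(\sum_j|f_j|^2\Bigr)^{1/a}\bigwedge_{l=1}^d i\,dz_l\wedge d\bar z_l ,
$$
which is closed because the $f_j$ depend only on $z_1,\ldots,z_d$. So $\Theta$ is closed on $M_0$. The form $\dd v\wedge\Theta\wedge\omega^{m-d-1}$ is therefore exact, with a compactly supported primitive. It equals $(m-d-1)!\,w\,\square_Fv$ times the volume form.
\end{demo}

\begin{prop}\label{bochner}
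We have $\displaystyle\int_{M_0}w\Bigl(\frac\psi a+|\partial\ell|^2\Bigr)\leq d(d+1)\int_Mw$.
\end{prop}

\begin{demo}
Let $\chi:\R\fd[0,1]$ be smooth and non-decreasing, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Let $A$ and $B$ be the primitives of $\chi(t)e^t$ and of $\chi(t)$ which vanish near $-\infty$. The functions $A(\ell)$ and $B(\ell)$ are smooth and have compact support in $M_0$. Write $\chi$ and $\chi'$ for $\chi(\ell)$ and $\chi'(\ell)$. Stokes' formula and Lemma~\ref{leafwise} give
$$
\begin{array}{l}
\displaystyle 0=\int_M\square A(\ell)=\int_{M_0}w\bigl(\chi\,\square\ell+(\chi+\chi')|\partial\ell|^2\bigr),\\[3mm]
\displaystyle 0=\int_Mw\,\square_FB(\ell)=\int_{M_0}w\bigl(\chi\,\square_F\ell+\chi'|\partial_F\ell|^2\bigr).
\end{array}
$$
Subtracting, we obtain
$$
\int_{M_0}w\,\chi\,\bigl(\square_P\ell+|\partial\ell|^2\bigr)=-\int_{M_0}w\,\chi'\,|\partial_P\ell|^2\leq0 .
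$$
By Lemma~\ref{pointwise},
$$
\int_{M_0}w\,\chi\,\Bigl(\frac\psi a+|\partial\ell|^2\Bigr)\leq d(d+1)\int_M w .
$$
It remains to replace $\chi(t)$ by $\chi_n(t)=\chi(t+n)$ and to let $n$ tend to infinity, using monotone convergence.
\end{demo}

\subsection{Proof of Theorem~\ref{ineq}}\hfill

If $g\in\SL(h,\C)$, then $gs$ is again a transverse system. We use this freedom to make our test functions have mean zero.

\begin{lemma}\label{balance}
After replacing $s$ by $gs$ for a suitable $g\in\SL(h,\C)$, we have
$$
\int_{M_0}\sqrt w\,\Bigl(\Pi-\frac1h\,{\rm Id}\Bigr)=0 .
$$
\end{lemma}

\begin{demo}
The function $I(g)=\int_M|gs|^{1/a}$ is defined and continuous on the space of all $h\times h$ matrices, and it is homogeneous of degree $1/a$. It is positive at $g\neq0$ because the $s_j$ are linearly independent. Hence it is proper, and it attains a minimum on the closed subset $\SL(h,\C)$. We may assume that the minimum is attained at the identity. If $T$ is Hermitian and traceless, then $|e^{tT}s|^2=|s|^2\,\tr(e^{2tT}\Pi)$, so that
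$$
0=\frac{d}{dt}\Big|_{t=0}I(e^{tT})=\frac1a\int_{M_0}\sqrt w\;\tr(T\Pi).
$$
Thus $\int\sqrt w\,\Pi$ is a scalar matrix, and $\tr\Pi=1$ determines the scalar.
\end{demo}

Assume that $s$ is as in the lemma and set $v=\sqrt w\,(\Pi-\frac1h{\rm Id})$ on $M_0$, and $v=0$ elsewhere. This is a continuous function on $M$, of mean zero, with values in Hermitian matrices. The matrix $\Pi-\frac1h{\rm Id}$ has constant squared norm $1-\frac1h$, so it is orthogonal to its derivatives. Hence on $M_0$
$$
|v|^2=\Bigl(1-\frac1h\Bigr)w,\qquad
|\partial v|^2=w\,\psi+\Bigl(1-\frac1h\Bigr)\frac w4\,|\partial\ell|^2\leq a\,w\Bigl(\frac\psi a+|\partial\ell|^2\Bigr).
$$
The last expression is integrable by Proposition~\ref{bochner}.

The functions $v_n=\chi_n(\ell)\,v$ are smooth on $M$ and converge uniformly to $v$. On $M_0$ we have
$$
\partial v_n-\partial v=(\chi_n(\ell)-1)\,\partial v+\chi_n'(\ell)\,v\,\partial\ell ,
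$$
which tends to zero in $L^2$ by dominated convergence. So $v$ belongs to $W^{1,2}(M)$. We apply (\ref{poincare}) to the coordinates of $v$ in an orthonormal basis of the Hermitian matrices, and we sum. By Proposition~\ref{bochner},
$$
\lambda_1(M)\Bigl(1-\frac1h\Bigr)\int_Mw\ \leq\ \int_{M_0}|\partial v|^2\ \leq\ a\,d(d+1)\int_Mw .
$$
This proves Theorem~\ref{ineq}.\fin

\section{Representations of small dimension}\label{reps}

\subsection{The Shafarevich dimension is large}\hfill

The following result does not involve the dimension of the representation.

\begin{theo}\label{sdlarge}
For every $d\geq1$ there is a constant $C(d)$ with the following property. Let $\G$ be a torsion-free uniform lattice of $\SU(m,1)$, for any $m$. Suppose that $\G$ has a linear representation $\rho$ in characteristic zero, with infinite image, such that the identity component of its Zariski closure is semisimple and $\sd(\rho)\leq d$. Then $\lambda_1(M)\leq C(d)$.

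In particular, if $\G$ is a congruence lattice and $\frac{25}{64}\bigl(m-\frac{25}{64}\bigr)>C(d)$, it has no such representation.
\end{theo}

\begin{demo}
The entries of $\rho$ generate a finitely generated field, so we may assume that $\rho$ is a complex representation. By Selberg's lemma there is a normal subgroup $\G'$ of finite index in $\G$ whose image is torsion-free and has connected Zariski closure. Let $M'=\G'\backslash\Bm$ and $H=\G/\G'$. Let $M'\dashrightarrow Y$ be the Shafarevich map of the restriction of $\rho$ to $\G'$, and $d'=\dim Y$. We have $1\leq d'\leq d$, and $Y$ is of general type by Theorem~\ref{gentype}.

The subgroup $\G'$ need not be a congruence subgroup, so we have to go back to $M$. The group $H$ acts on $M'$ by deck transformations, and these preserve the class of subvarieties on which $\rho$ has finite image. By uniqueness of the Shafarevich map, $H$ acts birationally on $Y$ and the map is equivariant. Replacing $Y$ by an equivariant smooth projective model, we may assume that the action is regular.

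By Theorem~\ref{hmx} there are two linearly independent $H$-invariant sections of $K_Y^{\otimes a(d')}$. Their pull-backs to $M'$ are $H$-invariant, so they descend to $M$. There they form a transverse system of codimension $d'$ and weight $a(d')$. Theorem~\ref{ineq} gives the result with
$$
C(d)=\max_{1\leq d'\leq d}\,2\,a(d')\,d'(d'+1).
$$
The last assertion follows from Proposition~\ref{gap}.
\end{demo}

We now prove Theorem~\ref{main}. Put $N'=2N^2$ and choose $m_0(N)$ such that
$$
\frac{25}{64}\Bigl(m_0(N)-\frac{25}{64}\Bigr)>C(N'^2).
$$
Let $\G$ be a congruence lattice with $m\geq m_0(N)$. We shall prove (a) and (b) for all representations of dimension at most $N'$, since this is what the proof of (c) requires.

\subsection{Non-archimedean targets}\label{nonarch}\hfill

Let $k$ be non-archimedean and $G^\circ$ semisimple, and suppose that $\rho(\G)$ is unbounded. After a finite extension of $k$, the adjoint group of $G^\circ$ is a product of absolutely simple $k$-groups $G_1,\ldots,G_t$, with Lie algebras $\gg_1,\ldots,\gg_t$. The finite index subgroup $\G_0=\rho^{-1}(G^\circ)$ has Zariski dense projections $\rho_j:\G_0\fd G_j(k)$. Let $J$ be the set of indices $j$ for which $\rho_j$ is unbounded. It is not empty, because isogenies are proper.

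The group $\G$ permutes the factors $G_j$ by conjugation and preserves $J$. Let $\sigma$ be its representation on $\bigoplus_{j\in J}\gg_j$. Then $\sigma$ has infinite image, and the identity component of its Zariski closure is semisimple. Applying Theorem~\ref{padic} on the projective manifold $\G_0\backslash\Bm$, we get
$$
\sd(\sigma)\leq\sum_{j\in J}\sd(\rho_j)\leq\sum_{j\in J}{\rm rk}\,G_j\leq N' .
$$
This contradicts Theorem~\ref{sdlarge}, and proves (a).

\subsection{Integrality and rigidity}\label{rigid}\hfill

Let now $k=\C$ and $G^\circ$ be semisimple. Suppose that $x=\tr\rho(\g)$ is not an algebraic integer for some $\g\in\G$. Whether $x$ is algebraic or transcendental, there are a prime $p$ and an embedding of $\Q(x)$ in $\overline\Q_p$ for which $|x|_p>1$. Since $\overline\Q_p$ has infinite transcendence degree over $\Q$, this embedding extends to the finitely generated field spanned by the entries of $\rho$. Its image lies in a finite extension of $\Q_p$. We obtain an unbounded representation, which contradicts (a). So all traces are algebraic integers.

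The representation $\rho$ is semisimple and corresponds to a polystable Higgs bundle $(E,\theta)$ on $M$. For $t\in\C^\star$ let $\rho_t$ be the semisimple representation which corresponds to $(E,t\theta)$. We use three facts from Simpson's theory~\cite{S1,S2}. The character of $\rho_t$ depends continuously on $t$. The Zariski closure of the image of $\rho_t$ is isomorphic to $G$, because multiplying Higgs fields by $t$ is an autoequivalence of the tensor category of semisimple local systems. Finally, the fixed points of this action of $\C^\star$ are the complex variations of Hodge structure. By the second fact and the previous paragraph, the traces of every $\rho_t$ are algebraic integers. By the first they do not depend on $t$. So $\rho_t\simeq\rho$, and $\rho$ underlies a variation of Hodge structure.

Assume that $G$ is connected. The simple ideals $\gg_j$ of its Lie algebra are simple and pairwise non-isomorphic $\G$-modules. This remains true for every $\rho':\G\fd G$ close enough to $\rho$. The Lie algebra of the Zariski closure of $\rho'(\G)$ is a submodule, so it is a sum of some of the $\gg_j$, and is semisimple. Hence $\rho'$ is a semisimple representation whose traces are algebraic integers. The space ${\rm Hom}(\G,G)$ is locally path connected, so the character is constant near $\rho$. This proves (b).

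\subsection{Discrete images}\hfill

Suppose that $\rho(\G)\subset\GL(N,\C)$ is discrete and not virtually solvable. We first reduce to the semisimple case. Let $L$ be the Zariski closure of $\rho(\G)$ in $\GL(N,\C)$, viewed as a real algebraic group. Let $\hh$ be its Lie algebra and $\rr$ the radical of $\hh$. Then $\hh/\rr$ is non-zero and has dimension at most $N'$. Let $\sigma$ be the adjoint representation of $\G$ on $\hh/\rr$. Its image is infinite, and the identity component of its Zariski closure is semisimple.

By Auslander's theorem~\cite[Theorem~8.24]{Ra}, the closure of the projection of a discrete subgroup modulo the radical has solvable identity component. Here the Lie algebra of this closure is normalized by a Zariski dense subgroup. It is thus a solvable ideal of $\hh/\rr$, and it vanishes. So $\sigma(\G)$ is discrete.

By Section~\ref{rigid}, the complexification of $\sigma$ underlies a complex variation of Hodge structure. Its period map is a $\sigma$-equivariant holomorphic map from $\Bm$ to a period domain $D$. The domain $D$ is homogeneous under a unitary group $\U(p,q)$ with $p+q\leq N'$, with compact stabilizers, and $\dim D\leq N'^2$. Let $\G'$ be a finite index subgroup of $\G$ such that $\sigma(\G')$ is torsion-free. Being discrete, $\sigma(\G')$ acts freely and properly on $D$. We get a holomorphic map of complex manifolds
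$$
\G'\backslash\Bm\fd\sigma(\G')\backslash D .
$$
The components of its fibres are subvarieties of codimension at most $N'^2$ on which $\sigma$ is trivial. Hence $\sd(\sigma)\leq N'^2$, which contradicts Theorem~\ref{sdlarge}.

Finally, suppose that $\rho(\G)\subset\GL(N,\Q)$ is not virtually solvable. Let $\sigma$ be the adjoint representation of $\G$ on the semisimple quotient of the Lie algebra of its Zariski closure. It is defined over $\Q$, has dimension at most $N^2$, and has infinite image. By (a) it is bounded over $\Q_p$ for every $p$, and since $\G$ is finitely generated it is $p$-integral for almost all $p$. So it preserves a lattice and its image is discrete. The previous paragraph applies to $\sigma$ and gives a contradiction. This proves (c), and completes the proof of Theorem~\ref{main}.\fin

\section{Holomorphic $1$-forms, curves and trees}\label{curves}

In this section we prove Theorem~\ref{explicit}. Theorems~\ref{gentype}, \ref{padic} and~\ref{hmx} are not used. The lower bound of Proposition~\ref{gap} is greater than $4$ for $m\geq11$, greater than $16$ for $m\geq42$, and greater than $24$ for $m\geq62$. So it is enough to bound $\lambda_1(M)$ by these numbers when the corresponding conclusion fails. The lattice $\G$ can then be any torsion-free uniform lattice.

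\subsection{Exterior products and free quotients}\hfill

\begin{prop}\label{wedge}
If $M$ has $r$ linearly independent holomorphic $1$-forms whose exterior product vanishes, then $\lambda_1(M)\leq r^2$.
\end{prop}

\begin{demo}
We may assume that $r\geq 2$ is the smallest integer for which such forms $\alpha_1,\ldots,\alpha_r$ exist. Put $d=r-1$ and $s_j=\bigwedge_{l\neq j}\alpha_l$. A non-trivial linear combination of the $s_j$ is the product of a basis of a hyperplane of the span of the $\alpha_l$. It is non-zero by minimality of $r$. So $s_1,\ldots,s_r$ are linearly independent.

Holomorphic forms on $M$ are closed. Near a point where $s_r\neq0$ we can therefore choose coordinates such that $\alpha_l=dz_l$ for $l\leq d$. Then $\alpha_r=\sum_{l\leq d}c_l\,dz_l$, and since $\alpha_r$ is closed the $c_l$ depend only on $z_1,\ldots,z_d$. Hence $(s_j)$ is a transverse system of codimension $d$ and weight $1$. Theorem~\ref{ineq} gives $\lambda_1(M)\leq\frac{d+1}{d}\,d(d+1)=r^2$.
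\end{demo}

This proves (d). A non-constant map to a curve of genus at least $2$ provides two independent forms with zero product, so that $\lambda_1(M)\leq4$.

Suppose that $\G$ surjects onto a non-abelian free group. Then there are linearly independent classes $x,y\in H^1(M,\R)$ with $x\cup y=0$. Write $x=[\alpha+\bar\alpha]$ and $y=[\beta+\bar\beta]$ with $\alpha$ and $\beta$ holomorphic. The $(2,0)$-component of $x\cup y$ is $\alpha\wedge\beta$, so $\alpha\wedge\beta=0$. If we had $\beta=c\,\alpha$, then $c$ would not be real and $x\cup y=(\bar c-c)[\alpha\wedge\bar\alpha]$ would be non-zero. So $\alpha$ and $\beta$ are linearly independent, and again $\lambda_1(M)\leq4$. This proves (a).

\subsection{Orbifold curves}\hfill

Let $f:M\fd C$ be a surjective holomorphic map with connected fibres onto a closed Riemann surface of genus $g$. The orbifold base of $f$ is $C$ with a cone point of order $n_j$ at each point $p_j$ over which the multiplicities of the components of the fibre have greatest common divisor $n_j\geq2$.

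\begin{lemma}\label{orbi}
Assume that the orbifold base of $f$ is hyperbolic. If $g\geq1$, then $\lambda_1(M)\leq16$. If $g=0$ and there are at least four cone points, then $\lambda_1(M)\leq24$.
\end{lemma}

\begin{demo}
Let $D_a=aK_C+\sum_j\lfloor a(1-1/n_j)\rfloor\,p_j$. Along a component of multiplicity $n\geq n_j$ of the fibre over $p_j$, the pull-back of a section of $D_a$ vanishes to order at least
$$
a(n-1)-n\,a\Bigl(1-\frac1{n_j}\Bigr)\geq0 .
$$
So sections of $D_a$ pull back to holomorphic sections of $(\Omega^1)^{\otimes a}$. If $h^0(D_a)\geq2$, Theorem~\ref{ineq} with $d=1$ and $h=2$ gives $\lambda_1(M)\leq4a$.

If $g\geq2$ we take $a=1$. If $g=1$ there is a cone point, so $\deg D_4\geq2$ and we take $a=4$. If $g=0$, hyperbolicity forces either at least five cone points or a cone point of order at least $3$. In both cases $\deg D_6\geq-12+13=1$, and we take $a=6$.
\end{demo}

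By the theorem of Bieri, Neumann and Strebel~\cite{BNS}, the commutator subgroup of $\G$ is finitely generated unless some non-zero class of $H^1(\G,\R)$ is exceptional. Delzant~\cite{De10} proved that an exceptional class of a compact K\"ahler manifold is pulled back by a fibration onto a hyperbolic orbifold of genus at least $1$. In that case $\lambda_1(M)\leq16$. A subgroup which contains the commutator subgroup is an extension of a finitely generated abelian group by it, so (b) follows.

Suppose that $\G$ acts on a simplicial tree without fixing a point or an end and without preserving a line. By~\cite{GS,De08}, the action on the minimal invariant subtree factors through the orbifold fundamental group of the base of a fibration onto a hyperbolic orbifold. This base is not a sphere with three cone points, because every action of a triangle group on a tree has a fixed point. Hence $\lambda_1(M)\leq24$.

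Finally, a surface of general type has second plurigenus $K^2+\chi({\mathcal O})\geq2$, computed on its minimal model. If $M$ has a dominant rational map to such a surface, Theorem~\ref{ineq} with $a=d=h=2$ gives $\lambda_1(M)\leq24$. This proves (c), and completes the proof of Theorem~\ref{explicit}.\fin

\end{document}
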